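\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\epsilon}

\title{Classification of ancient mean curvature flows\\ asymptotic to an area minimizing quadratic cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the ancient mean curvature flows whose tangent flow at infinity is an area minimizing quadratic cone of multiplicity one. Up to symmetries of the equation, a smooth flow of this kind is a stationary leaf of the Hardt--Simon foliation or one of two nonstationary mean convex flows, which we construct. No symmetry, convexity or one-sidedness is assumed. We also consider the product of a regular, strictly stable, strictly minimizing cone with a Euclidean space. We show that an ancient flow which lies on one side of it, and has less than twice its entropy, is a stationary leaf. These results confirm two conjectures of Park.
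\end{abstract}

\noindent\textbf{Keywords:} Mean curvature flow, ancient flow, minimal quadratic cone, Hardt--Simon foliation

\tableofcontents

\section{Introduction}
A family of hypersurfaces $\M=(M_t)$ in Euclidean space moves by mean curvature if its normal velocity is the mean curvature vector $\vec H=-H\nu$. The flows obtained by blowing up singularities are ancient, that is, defined on an interval $(-\infty,T)$. If an ancient flow has finite entropy and $\lambda_i\to0$, then by Huisken's monotonicity formula \cite{Hu} the flows $\lambda_iM_{\lambda_i^{-2}t}$ subconverge to a self-shrinking flow, called a tangent flow at infinity. One would like to recover the flow from this limit.

For round cylinders this problem was solved by Bamler--Lai \cite{BL}, following work that includes \cite{ADS,CHHW}. Flows on one side of a smooth asymptotically conical shrinker were classified in \cite{CCMS}. Minimal cones are shrinkers as well, but they are singular. They arise as singularity models \cite{V,St,Huang}, and Fang--Han \cite{FH1,FH2} recently proved uniqueness of such tangent flows at singular points for a large class of cones.

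The stationary version of the problem is well understood for the cones considered here. Minimal hypersurfaces asymptotic to quadratic cones were classified by Simon--Solomon \cite{SS} and Mazet \cite{Ma}; see also \cite{ESp}. Liouville theorems on one side of a minimizing cone are due to Hardt--Simon \cite{HS} for regular cones, and to Simon \cite{Si} and Edelen--Sz\'ekelyhidi \cite{ESz} for cylindrical cones.

The parabolic problem was posed by Park \cite{P} for the quadratic cones
\[
\Sigma=\{x=(x',x'')\in\R^n\times\R^m : (m-1)|x'|^2=(n-1)|x''|^2\}.
\]
For $n+m\ge10$, he considered smooth flows that are asymptotic to $\Sigma$ and lie on one side of it. He proved that they have unique asymptotics, and that the mean convex ones are stationary leaves of the Hardt--Simon foliation \cite[theorems 1.1 and 1.3]{P}. He conjectured that mean convexity is unnecessary, and that a nonstationary flow exists once one-sidedness is dropped \cite[remarks 1.2 and 1.4]{P}.

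We prove both conjectures, and we classify the flows asymptotic to $\Sigma$ whenever $\Sigma$ is area minimizing. This is the case when $n,m\ge2$ and $n+m\ge9$, and when $(n,m)=(4,4),(3,5),(5,3)$. Put
\[
d=n+m-1,\qquad \alpha=\frac{-(d-2)+\sqrt{d^2-8d+8}}{2}\in[-2,-1),\qquad N=d+2\alpha .
\]
We write $S_s$, $s\in\R$, for the leaves of the Hardt--Simon foliation. They are labelled so that $S_0=\Sigma$, the leaf $S_s$ is asymptotic to the normal graph of $s|x|^\alpha$ over $\Sigma$, and the leaves with $s>0$ meet $\{x'=0\}$. Let $f$ be the function that equals $s$ on $S_s$. Our first result provides the nonstationary flows.

\begin{theorem}\label{thm:exist}
Let $\Sigma$ be an area minimizing quadratic cone. There are two smooth, properly embedded, $O(n)\times O(m)$ invariant, strictly mean convex flows $\M^\pm=(M^\pm_t)_{t<0}$ which become singular at time $0$ and satisfy
\begin{equation}\label{eq:type}
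\sup\big\{\,|f(x)\pm(|x|^2+2Nt)| : x\in M_t^\pm,\ |x|\le R,\ -R^2\le t<0\,\big\}=o(R^2)\quad\text{as }R\to\infty .
\end{equation}
Their tangent flow at infinity is $\Sigma$ with multiplicity one, and $|t|^{-1/(1-\alpha)}M_t^\pm\to S_{\pm2N}$ locally smoothly as $t\to-\infty$.
\end{theorem}

For the uniqueness results we allow weak solutions. We use the following assumptions.
\begin{enumerate}[label=(H\arabic*)]
\item $\M$ is a nonzero, unit regular, integral Brakke flow on $(-\infty,T)$, $T\le\infty$, with finite entropy.
\item Some tangent flow at infinity of $\M$ is $\Sigma$ with multiplicity one.
\item $\M$ is supported in the closure of one component of the complement of $\Sigma$, and the supremum of the entropies of its time slices is less than twice the entropy of $\Sigma$.
\end{enumerate}
For a smooth, properly embedded flow, (H2) already bounds the entropy by that of $\Sigma$, by the localized monotonicity argument in \cite[lemma 3.1]{P}.

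\begin{theorem}\label{thm:class}
Let $\Sigma$ be an area minimizing quadratic cone, and let $\M$ satisfy \textup{(H1)} and \textup{(H2)}. After a rigid motion, a time translation and a parabolic dilation, one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\M$ is the stationary flow $\Sigma$, $S_1$ or $S_{-1}$.
\item $\M$ coincides with $\M^+$ or with $\M^-$ for all $t<\min(T,0)$.
\end{enumerate}
If $\M$ is smooth, then $\Sigma$ does not occur in \textup{(i)}, and $T\le0$ in \textup{(ii)}.
\end{theorem}

\begin{remark}
In particular, every smooth eternal flow asymptotic to $\Sigma$ is stationary. Theorem \ref{thm:class} does not describe weak flows after the singular time of $\M^\pm$, and we do not treat quadratic cones that fail to be area minimizing.
\end{remark}

For one-sided flows we can allow many more cones, and (H2) is not needed.

\begin{theorem}\label{thm:onesided}
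Let $\Sigma_0\subset\R^{d+1}$ be a nonflat, strictly stable, strictly minimizing hypercone which is smooth away from the origin. Let $l\ge0$ and $\Sigma=\Sigma_0\times\R^l$. If $\M$ satisfies \textup{(H1)} and \textup{(H3)}, then $\M$ is the stationary multiplicity one flow $S\times\R^l$, where $S$ is $\Sigma_0$ or a leaf of its Hardt--Simon foliation.
\end{theorem}

\begin{remark}
Theorem \ref{thm:onesided} contains both main theorems of \cite{P}, and for stationary $\M$ it is the theorem of \cite{ESz}. The entropy bound is sharp, as a union of two leaves shows. The flows $\M^\pm$ show that one-sidedness cannot be dropped, even for mean convex flows.
\end{remark}

We now describe the proofs. As in \cite{Sz,ESz}, we measure the distance from a flow to $\Sigma$ by the size of $f$. The main step is proposition \ref{prop:lin}: if $|f|\le\eps$ along a flow, then $f/\eps$ is close to a solution of a linear equation, uniformly up to the singular set of $\Sigma$. This is a parabolic counterpart of the non-concentration estimates of \cite{Sz,ESz}. We prove it with barriers that are graphs over $\Sigma$, a blowup at the scale of the leaves, and a strong maximum principle at the singular set. Theorem \ref{thm:onesided} follows in a few lines.

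On a quadratic cone, the solutions of the linear equation with at most linear growth come from changing the leaf, from translations and from rotations, with one exception: $|x|^\alpha(|x|^2+2Nt)$. This is the mode just below those used by Vel\'azquez \cite{V}. We remove rotations by an iteration of the type used in \cite{AA,ESp}, and we then show that one of the remaining modes dominates. If the exceptional mode dominates, the flow drifts slowly through the foliation. To compare two such flows, we fix the free parameters by orthogonality conditions, as in \cite{ADS}, and use a weighted blowup argument of the kind found in \cite{BK,St,P}. Finally, we obtain $\M^\pm$ by blowing up a flow which is forced to cross the cone.

Section \ref{sec:prelim} contains preliminaries, and section \ref{sec:lin} contains the linearization result. Theorem \ref{thm:onesided} is proved in section \ref{sec:onesided}. Sections \ref{sec:asym} and \ref{sec:unique} prove theorem \ref{thm:class}, given theorem \ref{thm:exist}. Section \ref{sec:exist} proves theorem \ref{thm:exist}.

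\section{Preliminaries}\label{sec:prelim}
In sections \ref{sec:prelim}--\ref{sec:onesided}, $\Sigma=\Sigma_0\times\R^l$ is as in theorem \ref{thm:onesided}. Area minimizing quadratic cones are of this form, with $l=0$; see \cite[section 3]{HS} and \cite[section 2]{ESp}. We write
\[
z=(x,y)\in\R^{d+1}\times\R^l,\qquad r=|x|,\qquad X=(z,t),\qquad |X|=(|z|^2+|t|)^{1/2}.
\]
The set $\{r=0\}$ is called the axis. The regular part $\Sigma^*=\Sigma\setminus\{r=0\}$ is connected. We denote its unit normal by $\nu$, and the entropy of $\Sigma$ by $\Theta$.

\subsection{Minimal cones and their foliations}
Let $\phi_1>0,\phi_2,\dots$ be an orthogonal basis of eigenfunctions on the link of $\Sigma_0$, with $(\Delta+|A|^2)\phi_i=-\mu_i\phi_i$ and $\mu_1<\mu_2\le\cdots$. For quadratic cones we take $\phi_1=1$. Strict stability means that $\mu_1>-(d-2)^2/4$. Let $\alpha_i$ be the larger root of $\alpha_i(\alpha_i+d-2)=\mu_i$, and put
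\[
\alpha=\alpha_1\in\big(-\tfrac{d-2}{2},0\big),\qquad N=d+2\alpha>2,\qquad J=r^\alpha\phi_1 .
\]
The Jacobi operator $L=\Delta_\Sigma+|A_\Sigma|^2$ satisfies, for $W=W(r,y,t)$,
\begin{equation}\label{eq:H}
(\partial_t-L)(JW)=J\,\cH W,\qquad \cH=\partial_t-\partial_r^2-\frac{N-1}{r}\partial_r-\Delta_y .
\end{equation}

By Hardt--Simon \cite{HS}, each side of $\Sigma_0$ is foliated by the dilations of a smooth, connected, area minimizing hypersurface which meets rays transversally. Since $\Sigma_0$ is strictly minimizing, these two hypersurfaces can be scaled so that, outside a compact set, they are the normal graphs of $\pm J+e_\pm$, where $|\nabla^ke_\pm|\le C_kr^{\alpha-\delta-k}$ for some $\delta>0$ (see \cite[section 2]{ESz}). Let $S_{\pm1}$ be their products with $\R^l$. Put $S_0=\Sigma$ and $S_{\pm s}=s^{1/(1-\alpha)}S_{\pm1}$ for $s>0$, and define $f=s$ on $S_s$.

The graph function $\Psi_s$ of $S_s$ satisfies $\partial_s\Psi_s\to J$ locally uniformly as $s\to0$. Hence $f$ is $C^1$, and
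\begin{equation}\label{eq:f}
f(\lambda z)=\lambda^{1-\alpha}f(z),\qquad C^{-1}r^{-\alpha}\le|\nabla f|\le Cr^{-\alpha},\qquad \nabla f=J^{-1}\nu\ \text{ on }\Sigma^* .
\end{equation}

For a function $u$ on $\Sigma^*$, let $[u]=r^{-1}|u|+|\nabla u|+r|\nabla^2u|$. Where $[u]$ is small, mean curvature flow of the normal graph of $u$ takes the form
\begin{equation}\label{eq:graph}
\partial_tu=Lu+Q(u),\qquad |Q(u)|\le Cr^{-1}[u]^2 .
\end{equation}

\subsection{Integral Brakke flows}
We refer to \cite{Il} for Brakke flows. A point is regular if the flow is smooth and of multiplicity one near it. A flow is unit regular if all points of Gaussian density one are regular.

Fix $\Lambda\in(\Theta,2\Theta)$. From now on, a \emph{flow} is a unit regular integral Brakke flow with entropy at most $\Lambda$. By the monotonicity formula, this covers the flows in theorem \ref{thm:class}. We identify a flow with its spacetime support, and we write $\M/R$ for its image under $(z,t)\mapsto(z/R,t/R^2)$. A flow on $(T_0,T_1]$ is a flow on $(T_0,T_1)$ with its limit points at time $T_1$ added. At these points, regularity refers to backward neighborhoods.

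We use the following standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item Flows on $(T_j,0]$ with $T_j\to T_0\in[-\infty,0)$ subconverge to a flow on $(T_0,0]$. The supports converge locally in the Hausdorff sense. The convergence is smooth near regular points of the limit, including those at time $0$ \cite{Il,W,SW}.
\item Suppose that near $X_0=(z_0,t_0)$, for $t\le t_0$, a flow lies on one side of a smooth family of hypersurfaces $\Gamma_t$, and touches it at $X_0$. Let $\mathbf n$ be the normal of $\Gamma_t$ pointing away from that side, and let $\vec V$ be its velocity. Then $(\vec V-\vec H_\Gamma)\cdot\mathbf n\le0$ at $X_0$ \cite{AS,HW}.
\item If in (F2) the family is a stationary minimal hypersurface, then the flow contains it in a backward neighborhood of $X_0$. This follows from (F2) by Hopf's barrier argument; compare \cite[theorem 3.4]{CHHW}.
\item (Pseudolocality) A smooth flow which is initially a graph of small gradient in a ball of radius $\rho$ remains a graph, with interior estimates, in a smaller ball for a time $c\rho^2$ \cite{INS,EH}.
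\item A complete hypersurface of bounded curvature has a unique smooth evolution with bounded curvature, which continues until the curvature becomes unbounded \cite{EH,CY}.
\end{enumerate}

\begin{lemma}\label{lem:leaf}
A nonempty flow on $(T_0,0]$ which is contained in a leaf $S_s$, $s\in\R$, is the stationary multiplicity one flow $S_s$. In particular, flows converging to it converge smoothly near regular points of $S_s$, up to time $0$.
\end{lemma}
\begin{proof}[Proof of lemma \ref{lem:leaf}]
The mean curvature of almost every slice is perpendicular to it. By the constancy theorem, almost every slice is therefore an integer multiple $k(t)$ of $S_s$. Brakke's inequality shows that $k$ is nonincreasing. The entropy of $S_s$ is at least $\Theta$, so $k\le1$. Unit regularity prevents $k$ from dropping from $1$ to $0$. The last statement follows from (F1).
\end{proof}

\begin{lemma}\label{lem:frankel}
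A nonzero self-shrinking flow contained in $\{f\ge0\}$ or in $\{f\le0\}$ is the stationary multiplicity one flow $\Sigma$.
\end{lemma}
\begin{proof}[Proof of lemma \ref{lem:frankel}]
The slice $V$ at time $-1$ is an integral varifold that is stationary for the Gaussian metric, and so is $\Sigma$. The supports of any two such varifolds meet \cite[corollary C.4]{CCMS}. By Ilmanen's maximum principle \cite{Il2}, their intersection has positive Hausdorff measure in dimension $d+l-2$, so it contains a point of $\Sigma^*$. The maximum principle of Solomon--White \cite{SoW}, for a stationary varifold touching a smooth minimal hypersurface from one side, now gives $\Sigma\subset\operatorname{spt}V$.

Thus $V-|\Sigma|$ is again a one-sided integral varifold, stationary for the Gaussian metric. If it were nonzero, its support would contain $\Sigma$ too, and $V$ would have entropy at least $2\Theta$.
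\end{proof}

\subsection{The linearized equation}
Separation of variables gives solutions of $\partial_t\psi=L\psi$ of the form
\[
\psi=r^{\alpha_i}\phi_i\,p(r^2,t)\,h(y,t),
\]
where $p(\cdot,-1)$ is a Laguerre polynomial of order $k$ and $h(\cdot,-1)$ is a Hermite polynomial of order $k'$, both suitably scaled. Such a solution is parabolically homogeneous of degree $\beta(\psi)=\alpha_i+2k+k'$. We normalize these solutions so that at $t=-1$ they form an orthonormal basis of $L^2(\Sigma,e^{-|z|^2/4})$. For $t<0$, the functions
\[
\psi^*=|t|^{-\beta(\psi)-(d+l)/2}e^{-|z|^2/4|t|}\,\psi
\]
solve $(\partial_t+L)\psi^*=0$, and at each time they form the dual basis in the pairing of $L^2(\Sigma)$.

We call the numbers $\beta(\psi)$ \emph{degrees}. Let $\cP_\beta$ be the span of the $\psi$ with $\beta(\psi)\le\beta$. This space is finite dimensional, and $\cP_\alpha=\R J$. Since $\alpha_i>\alpha$ for $i\ge2$, the quotient $v/J$ extends continuously to the axis for every $v\in\cP_\beta$.

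\begin{lemma}\label{lem:liouville}
Let $-\frac{d-2}{2}<a\le\alpha\le\beta$. Let $v$ solve $\partial_tv=Lv$ on $\Sigma^*\times(-\infty,0]$, with $|v|\le Cr^a(1+|X|)^{\beta-a}$. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $v\in\cP_\beta$.
\item If $v\ge0$, then $v\in\R J$.
\item If $|v|\le Cr^a|X|^{\beta-a}$ and $\beta$ is not a degree, then $v=0$.
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of lemma \ref{lem:liouville}]
Test the equation with $\psi^*$, cut off at $r\sim\delta$. The cutoff error is $O(\delta^{a+\alpha+d-2})$, which tends to zero with $\delta$. So $\int_\Sigma v\psi^*$ is independent of $t$. It is $O(|t|^{(\beta-\beta(\psi))/2})$ as $t\to-\infty$, and hence it vanishes if $\beta(\psi)>\beta$. Completeness of the basis gives (i).

If $v\ge0$, its homogeneous part of highest degree is nonnegative. Unless that degree is $\alpha$, this part is orthogonal to $J>0$, which is impossible. This proves (ii). In (iii), a nonzero homogeneous part of lowest degree would have degree less than $\beta$, and this would violate the bound as $X\to0$.
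\end{proof}

\subsection{Domains and norms}
Let $P_R=\{|z|\le R,\ -R^2\le t\le0\}$. For a flow $\M$, and for a function $v$ on $\Sigma^*\times(-\infty,0]$, define
\[
D(\M,R)=R^\alpha\sup_{\M\cap P_R}|f|,\qquad \|v\|_R=R^\alpha\sup_{P_R}|v/J| .
\]
Here $\sup\emptyset=0$, and we write $D(R)$ when the flow is clear. The function $R^{-\alpha}D(R)$ is nondecreasing, and by \eqref{eq:f},
\[
D(\M,R)\le CR,\qquad D(\M/\lambda,R)=\lambda^{-1}D(\M,\lambda R).
\]
Since $\cP_\beta$ is finite dimensional, every $v\in\cP_\beta$ satisfies
\begin{equation}\label{eq:norms}
\|v\|_\rho\le C\rho^\beta\|v\|_1\quad(\rho\ge1),\qquad \|v\|_\rho\ge c\rho^\beta\|v\|_1\quad(\rho\le1),
\end{equation}
with constants depending only on $\Sigma$ and $\beta$.

\section{Linearization up to the singular set}\label{sec:lin}
In this section we show that the linearized equation governs $f$ even at the axis, where a flow need not be graphical or smooth.

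Fix a small $c_0>0$, and let $\cU=\{z+h\nu(z):z\in\Sigma^*,\ |h|<c_0r(z)\}$. On $\cU$, put $F(z+h\nu(z))=h/J(z)$. We regard functions of $(r,y,t)$ as functions on $\cU\times\R$ by evaluating them at the foot point $z$. By \eqref{eq:f}, $f$ and $F$ are comparable on $\cU$. Moreover, points where $|f|r^{\alpha-1}$ is small lie in $\cU$, and $f=(1+o(1))F$ as $|f|r^{\alpha-1}\to0$.

Suppose that $F\le W$ on a flow in a backward neighborhood of one of its points, with equality at that point, and that $[JW]$ is small there. By (F2), \eqref{eq:H} and \eqref{eq:graph}, at that point
\begin{equation}\label{eq:touch}
\cH W\le Cr^{-1-\alpha}[JW]^2 .
\end{equation}
Fix $0<\theta<\min(1,N-2)$. Since $\cH r^b=-b(b+N-2)r^{b-2}$, the functions $r^{-\theta}$, $-r^\theta$ and $-r^{1-\alpha}$ are strict supersolutions of $\cH$.

We begin with a strong maximum principle that includes the axis.

\begin{lemma}\label{lem:smp}
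Let $\M$ be a flow on $(-\infty,0]$, and let $s\in\R$ and $\eta,K>0$. Suppose that $f\le s$ on $\M$, and that $f\le s-\eta$ on $\M\cap\{r\ge K\}$. Then $f<s$ on $\M$.
\end{lemma}
\begin{proof}[Proof of lemma \ref{lem:smp}]
The regular part of $S_s$ is connected and reaches $\{r\ge K\}$. By (F3), $\M$ does not touch it. It remains to show, when $s=0$, that $\M$ does not meet the axis. After rescaling we may take $K=\frac12$.

For small $\eps,\kappa>0$ and any $\sigma_0>0$, consider on $\{0<r\le1,\ t\le0\}$ the function
\[
W=\eps\big(\sigma r^{-\theta}-r^{1-\alpha}\big),\qquad \sigma=\sigma_0\exp\big(\kappa(\sqrt{1+|y|^2}-t)\big).
\]
If $\kappa$ is small, then $\cH(\sigma r^{-\theta})\ge0$, so $\cH W\ge c\eps r^{-1-\alpha}$. The set $\{W\le0\}$ is compact and avoids the axis, and on it $[JW]\le C\eps$. These constants do not depend on $\sigma_0$. Fix $\eps$ so small that \eqref{eq:touch} fails on $\{W\le0\}$, that the graph of $JW$ over this set lies in $\cU$, and that $F<-\eps$ on $\M\cap\cU\cap\{r=1\}$.

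For $\sigma_0>1$ we have $F\le0<W$ on $\M\cap\cU\cap\{r\le1\}$. Now decrease $\sigma_0$. A first contact would occur in $\{W\le0,\ r<1\}$, contradicting \eqref{eq:touch}. Letting $\sigma_0\to0$, we obtain
\[
F\le-\eps r^{1-\alpha}\quad\text{on }\M\cap\cU\cap\{r\le1\}.
\]
A tangent flow of $\M$ at a point of the axis would therefore lie in $\{f\le0\}$ and be disjoint from $\Sigma^*$. Lemma \ref{lem:frankel} rules this out.
\end{proof}

\begin{proposition}\label{prop:lin}
Let $\M^j$ be flows on $(T_j,0]$, with $T_j\to T_0\in[-\infty,0)$, which all meet a fixed compact subset of $\{T_0<t\le0\}$. Let $\eps_j\to0$ be positive, and suppose that $f/\eps_j$ is bounded on $\M^j$ in each compact subset of $\{T_0<t\le0\}$, uniformly for large $j$. After passing to a subsequence, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Over an exhaustion of $\Sigma^*\times(T_0,0]$, the flows are normal graphs of functions $u_j$, and $u_j/\eps_j$ converges locally smoothly to a solution $v$ of $\partial_tv=Lv$.
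\item If $w=v/J$ extends continuously to the axis, then $f(X_j)/\eps_j\to w(X_0)$ whenever $X_j\in\M^j$ and $X_j\to X_0\in\{t>T_0\}$.
\end{enumerate}
\end{proposition}
\begin{proof}[Proof of proposition \ref{prop:lin}]
Part (i) follows from lemma \ref{lem:leaf}, \eqref{eq:graph} and interior estimates. It implies (ii) away from the axis. So let $X_0=(0,y_0,t_0)$ and $w_0=w(X_0)$. Multiplying $\eps_j$ by a constant, we may assume that $|f|\le\eps_j$ on $\M^j$ near $X_0$. Put $\lambda_j=\eps_j^{1/(1-\alpha)}$. By symmetry, it suffices to prove that $\limsup f(X_j)/\eps_j\le w_0$.

\emph{Step 1. For every $\eta\in(0,1)$ there is $K'$ such that}
\begin{equation}\label{eq:inter}
\limsup_{j\to\infty} f(X_j)/\eps_j\le w_0+3\eta\quad\text{whenever }X_j\in\M^j,\ X_j\to X_0,\ r(X_j)\ge K'\lambda_j .
\end{equation}
Let $q=|y-y_0|^2+(t-t_0)^2$. Choose a small $\delta$ such that $|w-w_0|\le\eta/3$ on $\{r\le\delta,\ q\le\delta^2\}$. On
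\[
\Omega_j=\{K\lambda_j\le r\le r_1,\ q\le\delta^2,\ t\le0\}
\]
consider
\[
W_j=w_0+\eta+5\delta^{-2}q-r^\theta+5(K\lambda_j/r)^\theta .
\]
Choose $r_1\le\delta$ so small that $r_1^\theta\le\eta/3$ and that $\cH(-r^\theta)$ dominates $|\cH(5\delta^{-2}q)|$ for $r\le r_1$. Then, for $K\ge1$,
\begin{equation}\label{eq:super}
\cH W_j\ge cr^{-2}(\lambda_j/r)^\theta\quad\text{on }\Omega_j .
\end{equation}
If $K$ is large, the points of $\M^j$ near $X_0$ with $r\ge K\lambda_j/2$ lie in $\cU$ and satisfy $|F-f|\le\eta\eps_j$. In particular $|F|\le2\eps_j$ there. Thus $F<\eps_jW_j$ on $\M^j\cap\Omega_j$ where $r=K\lambda_j$ or $q=\delta^2$. By (i), the same holds where $r=r_1$, for large $j$.

Suppose that the maximum $m_j$ of $F/\eps_j-W_j$ on $\M^j\cap\Omega_j$ is positive. Then $m_j\le4$, and the maximum is attained away from these boundary parts. We have $[\eps_jJ(W_j+m_j)]\le C_\delta(\lambda_j/r)^{1-\alpha}$. At the maximum point, \eqref{eq:touch} therefore gives
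\[
\cH W_j\le C_\delta r^{-2}(\lambda_j/r)^{1-\alpha}.
\]
Since $\theta<1-\alpha$ and $\lambda_j/r\le1/K$, this contradicts \eqref{eq:super} for large $K$. Hence $f\le\eps_j(W_j+\eta)$ on $\M^j\cap\Omega_j$, and \eqref{eq:inter} follows by taking $K'\gg K$.

\emph{Step 2.} Let $\bar w$ be the supremum of $\limsup f(X_j)/\eps_j$ over all sequences $X_j\in\M^j$ tending to $X_0$. Suppose that $\bar w>w_0+4\eta$ for some $\eta\in(0,1)$. Along a subsequence, choose $X_j=(x_j,y_j,t_j)\to X_0$ in $\M^j$ with $f(X_j)/\eps_j\to\bar w$. By step 1, $|x_j|\le K'\lambda_j$ for large $j$.

Restrict $\M^j$ to $t\le t_j$, translate $(0,y_j,t_j)$ to the origin, and rescale by $1/\lambda_j$. This divides $f$ by $\eps_j$. A subsequence converges to a flow on $(-\infty,0]$. By the definition of $\bar w$, the limit satisfies $f\le\bar w$, with equality at some point. By step 1, it satisfies $f\le\bar w-\eta$ for $r\ge2K'$. This contradicts lemma \ref{lem:smp}.
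\end{proof}

\begin{corollary}\label{cor:lin}
In proposition \ref{prop:lin}, suppose that $T_0=-\infty$ and that, for some $\beta\ge\alpha$,
\[
\limsup_{j\to\infty} D(\M^j,\rho)/\eps_j\le C\rho^\beta\quad\text{for all }\rho\ge1 .
\]
Then $v\in\cP_\beta$, the conclusion of \textup{(ii)} holds, and $D(\M^j,\rho)/\eps_j\to\|v\|_\rho$ for every $\rho>0$.
\end{corollary}
\begin{proof}[Proof of corollary \ref{cor:lin}]
Lemma \ref{lem:liouville} gives $v\in\cP_\beta$, so $v/J$ is continuous up to the axis. The upper bound for the limit of $D(\M^j,\rho)/\eps_j$ follows from (ii), and the lower bound from (i).
\end{proof}

\section{Uniqueness of one-sided flows}\label{sec:onesided}
\begin{proof}[Proof of theorem \ref{thm:onesided}]
We may assume that $f\ge0$ on $\M$. Choose any time less than $T$ as the origin of time, and restrict $\M$ to $t\le0$. By lemma \ref{lem:leaf}, it suffices to show that $f$ is constant on $\M$. Suppose that $f$ does not vanish identically on $\M$.

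By lemma \ref{lem:frankel}, every tangent flow at infinity is $\Sigma$, so $D(R)=o(R)$. Choose $R_j\ge j$ at which $R^{-2}D(R)$ is at least half of its supremum over $[j,\infty)$. Put $\eps_j=D(R_j)/R_j$, so that $\eps_j\to0$ and
\[
D(\M/R_j,\rho)\le2\eps_j\rho^2\quad\text{for }\rho\ge1 .
\]
Corollary \ref{cor:lin} gives a limit $v\ge0$ with $\|v\|_1=1$. By lemma \ref{lem:liouville}(ii), $v=J$.

For any $X\in\M$, the points $X/R_j\in\M/R_j$ tend to the origin. Hence
\[
\frac{f(X)}{\sup_{\M\cap P_{R_j}}f}=\frac{f(X/R_j)}{\eps_j}\longrightarrow1 .
\]
The denominator on the left does not depend on $X$, so $f$ is constant on $\M$.
\end{proof}

\section{Unique asymptotics}\label{sec:asym}
From now on, $\Sigma$ is an area minimizing quadratic cone, so $l=0$ and $J=r^\alpha$. In this section we determine the leading term at infinity of a flow satisfying (H1) and (H2).

On the link of $\Sigma$, a product of spherical harmonics of orders $i$ and $k$ has eigenvalue
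\[
\mu=(d-1)\Big(\frac{i(i+n-2)}{n-1}+\frac{k(k+m-2)}{m-1}-1\Big).
\]
The corresponding exponent is $\alpha$ for $(i,k)=(0,0)$, it is $0$ for $(1,0)$ and $(0,1)$, it is $1$ for $(1,1)$, and it is greater than $1$ in all other cases. Since $-2\le\alpha<-1$, the space $\cP_1$ is spanned by
\begin{equation}\label{eq:modes}
r^\alpha,\qquad b\cdot\nu,\qquad \Phi=r^\alpha(r^2+2Nt),\qquad Ax\cdot\nu,
\end{equation}
where $b\in\R^{d+1}$ and $A$ is antisymmetric (compare \cite[section 2]{P}). Their degrees are $\alpha$, $0$, $\alpha+2$ and $1$, respectively, and $0\le\alpha+2<1$. Fix $\beta_1>1$ such that there is no degree in $(1,\beta_1]$.

\begin{lemma}\label{lem:doubling}
Let $\M$ be a nonempty flow on $(-\infty,0]$. There are $C,R_0$ such that
\[
D(Q\M,\rho R)\le C\rho^{\beta_1}D(Q\M,R)
\]
for all rotations $Q$, all $R\ge R_0$ and all $\rho\ge1$.
\end{lemma}
\begin{proof}[Proof of lemma \ref{lem:doubling}]
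Otherwise there are rotations $Q_j$ and radii $R_j\to\infty$ such that the supremum of $R^{-\beta_1}D(Q_j\M,R)$ over $R\ge R_j$ exceeds $j$ times its value at $R_j$. This supremum is finite. Choose $R_j'\ge R_j$ where at least half of it is attained. Put $\M^j=Q_j\M/R_j'$, $\eps_j=D(\M^j,1)>0$ and $\sigma_j=R_j/R_j'$. Then
\begin{equation}\label{eq:doub}
D(\M^j,\rho)\le2\eps_j\rho^{\beta_1}\quad(\rho\ge\sigma_j),\qquad D(\M^j,\sigma_j)=o(\eps_j).
\end{equation}
Pass to a subsequence along which $\eps_j$, $\sigma_j$ and $\M^j$ converge. If $\lim\eps_j>0$, we use that the limit flow is self-similar; this gives $D(\M^j,\rho)/\eps_j\to\rho$. If $\eps_j\to0$, corollary \ref{cor:lin} gives $D(\M^j,\rho)/\eps_j\to\|v\|_\rho$, with $v\in\cP_1$ and $\|v\|_1=1$.

In both cases the limit is at least $c\rho$ for $\rho\le1$, by \eqref{eq:norms}. This contradicts the first part of \eqref{eq:doub} if $\sigma_j\to0$, and the second part otherwise.
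\end{proof}

\begin{lemma}\label{lem:rotation}
Let $\M$ be a flow on $(-\infty,0]$ satisfying \textup{(H2)}, and let $\omega_0\in(\alpha+2,1)$. There is a rotation $Q_\infty$ such that $D(Q_\infty\M,R)=O(R^{\omega_0})$ as $R\to\infty$.
\end{lemma}
\begin{proof}[Proof of lemma \ref{lem:rotation}]
Every $v\in\cP_1$ with $\|v\|_1=1$ can be written as $v'+Ax\cdot\nu$, with $v'\in\cP_{\alpha+2}$ and $|A|\le C_1$. By \eqref{eq:norms}, there is $K>1$, independent of $v$, such that $\|v'\|_K\le\frac12K^{\omega_0}$.

We claim that if $R$ is large and $\eps=D(Q\M,R)/R$ is small, then there is a rotation $Q'$ with
\begin{equation}\label{eq:improve}
|Q'-Q|\le2C_1\eps,\qquad D(Q'\M,KR)\le K^{\omega_0}D(Q\M,R).
\end{equation}
If $\eps=0$, we can take $Q'=Q$ by lemma \ref{lem:doubling}. Suppose the claim fails for $Q_j$, $R_j\to\infty$ and $0<\eps_j\to0$. By lemma \ref{lem:doubling} and corollary \ref{cor:lin}, the flows $Q_j\M/R_j$ give a limit $v=v'+Ax\cdot\nu$ as above. Since $f$ is $C^1$,
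\[
f(e^{-\eps_jA}x)=f(x)-\eps_j\nabla f(x)\cdot Ax+o(\eps_j)
\]
locally uniformly. Put $Q_j'=e^{-\eps_jA}Q_j$. By \eqref{eq:f} and proposition \ref{prop:lin}(ii),
\[
\limsup_{j\to\infty} D(Q_j'\M/R_j,K)/\eps_j\le\|v'\|_K .
\]
So \eqref{eq:improve} holds for large $j$, which proves the claim.

By (H2), the claim applies with $Q=I$ at some large $R$. Iterating, we obtain rotations $Q_k$ with $D(Q_k\M,K^kR)\le CK^{k\omega_0}$ and $|Q_{k+1}-Q_k|\le CK^{k(\omega_0-1)}$. They converge to some $Q_\infty$. The lemma follows because $|D(Q\M,\rho)-D(Q'\M,\rho)|\le C|Q-Q'|\rho$, by \eqref{eq:f}.
\end{proof}

\begin{proposition}\label{prop:asym}
Let $\M$ be a flow on $(-\infty,0]$ with $D\not\equiv0$ and $D(R)=O(R^{\omega_0})$ for some $\omega_0<1$. Then there are $\omega\in\{\alpha,0,\alpha+2\}$ and a nonzero solution
\[
v=c\,r^\alpha+b\cdot\nu+a\,\Phi ,
\]
homogeneous of degree $\omega$, with the following properties. As $R\to\infty$, the graph function $u$ of $\M$ satisfies $R^{-\omega}u(Rx,R^2t)\to v$ locally smoothly on $\Sigma^*\times(-\infty,0]$. Moreover, $D(R)$ is comparable to $R^\omega$, and
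\begin{equation}\label{eq:asym}
\sup_{\M\cap P_R}\big|f-c-b\cdot\nabla f-a(|x|^2+2Nt)\big|=o(R^{\omega-\alpha}).
\end{equation}
\end{proposition}
\begin{proof}[Proof of proposition \ref{prop:asym}]
Let $\omega=\limsup_{R\to\infty}\log D(R)/\log R\in[\alpha,\omega_0]$. Put
\[
\omega_1=\frac{1+\omega_0}{2},\qquad \kappa=\frac{1-\omega_1}{2-\alpha},\qquad \delta=\kappa\min(1,N-2).
\]
Fix $\omega'\in(\omega,\omega_1)$ which is less than $\omega+\delta/2$ and less than every degree exceeding $\omega$. Then $D(R)=O(R^{\omega'})$.

\emph{Step 1. The graphical region.} Let $t=-R^2$ with $R$ large. By the choice of $\kappa$,
\[
r^{\alpha-1}(r+R)^{\omega'-\alpha}\le CR^{-\kappa}\quad\text{for }r\ge\tfrac12R^{1-\kappa}.
\]
Suppose that $M_t$ meets $\partial B_r$ for such an $r$. After rescaling by $1/r$ about $(0,t)$, the flow satisfies $|f|\le C_KR^{-\kappa}$ on each $P_K$. By lemma \ref{lem:leaf}, it is a small graph over an annulus around radius $r$, during a time interval of length $r^2$. Since $M_t$ meets $\partial B_R$, again by lemma \ref{lem:leaf}, overlapping annuli show that $M_t$ is a graph over $\{r\ge R^{1-\kappa}\}$. There, interior estimates give
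\begin{equation}\label{eq:ubound}
[u]\le Cr^{\alpha-1}(r+R)^{\omega'-\alpha}\le CR^{-\kappa}.
\end{equation}

\emph{Step 2. The coefficients.} Let $\chi$ be a smooth function which vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. For each basis element $\psi\in\cP_1$, put
\[
A_\psi(R)=\int_\Sigma\chi(r/R^{1-\kappa})\,u\,\psi^*\,\Big|_{t=-R^2}.
\]
We have $|\psi^*|+r|\nabla\psi^*|\le CR^{-\beta(\psi)-\alpha-d}r^\alpha e^{-r^2/8R^2}$. Hence $|A_\psi|\le CR^{\omega'-\beta(\psi)}$.

Differentiate in $t$, use \eqref{eq:graph}, and integrate by parts. Since $(\partial_t+L)\psi^*=0$, only the derivatives of the cutoff and the term $Q(u)$ contribute. By \eqref{eq:ubound}, the former contribute at most
\[
C(R^{1-\kappa})^{N-2}R^{\omega'-\beta(\psi)-N}=CR^{\omega'-\beta(\psi)-2-\kappa(N-2)}.
\]
Also $|Q(u)|\le CR^{-\kappa}r^{\alpha-2}(r+R)^{\omega'-\alpha}$. As $N>2$, this term contributes at most $CR^{\omega'-\beta(\psi)-2-\kappa}$. Therefore
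\[
|A_\psi'(R)|\le CR^{\omega-\beta(\psi)-1-\delta/2}.
\]
We integrate this from $\infty$ if $\beta(\psi)\ge\omega$, noting that $A_\psi\to0$ when $\beta(\psi)>\omega$. If $\beta(\psi)<\omega$, we integrate from a fixed radius. For some $\delta'>0$, we obtain
\begin{equation}\label{eq:coeff}
R^{\beta(\psi)}A_\psi(R)=c_\psi R^\omega+O(R^{\omega-\delta'}),\qquad c_\psi=0\ \text{ unless }\beta(\psi)=\omega .
\end{equation}

\emph{Step 3. Conclusion.} Let $R_j\to\infty$. By lemma \ref{lem:doubling} and corollary \ref{cor:lin}, the functions $u(R_jx,R_j^2t)/D(R_j)$ subconverge to some $\sum a_\psi\psi\in\cP_1$ of norm $\|\cdot\|_1$ equal to one. At $t=-1$, on the support of the cutoff, lemma \ref{lem:doubling} bounds these functions by $Cr^\alpha(1+r)^{\beta_1-\alpha}$. By dominated convergence,
\[
R_j^{\beta(\psi)}A_\psi(R_j)/D(R_j)\to a_\psi .
\]
Hence $D(R)$ is comparable to $\sum_\psi R^{\beta(\psi)}|A_\psi(R)|$ for large $R$.

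If all $c_\psi$ vanished, \eqref{eq:coeff} would give $D(R)=O(R^{\omega-\delta'})$, contrary to the definition of $\omega$. So $\omega$ is a degree, and $D(R)$ is comparable to $R^\omega$. Every subsequential limit of $R^{-\omega}u(Rx,R^2t)$ then equals $v=\sum c_\psi\psi$. Finally, \eqref{eq:asym} follows from proposition \ref{prop:lin}(ii) and \eqref{eq:f}.
\end{proof}

\begin{definition}
A nonempty flow $\M$ on $(-\infty,0]$ is \emph{of type $\pm$} if
\[
\sup_{\M\cap P_R}\big|f\pm(|x|^2+2Nt)\big|=o(R^2)\quad\text{as }R\to\infty .
\]
\end{definition}
This condition does not depend on which time in the domain of the flow is called $0$, provided it holds for the latest time considered. For a flow of type $\pm$, proposition \ref{prop:asym} holds with $v=\mp\Phi$.

\begin{corollary}\label{cor:tri}
Let $\M$ be a flow on $(-\infty,0]$ satisfying \textup{(H2)}. After a rigid motion and a parabolic dilation, $\M$ is a stationary leaf $S_s$, $s\in\R$, or it is of type $+$ or $-$.
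\end{corollary}
\begin{proof}[Proof of corollary \ref{cor:tri}]
Rotate $\M$ as in lemma \ref{lem:rotation}. If $D\equiv0$, then $\M$ is $\Sigma$, by lemma \ref{lem:leaf}. Otherwise, apply proposition \ref{prop:asym}.

Suppose that $b\ne0$, so that $\omega=0$. By \eqref{eq:f} and the continuity of $\nabla f$,
\[
f(x-b)=f(x)-b\cdot\nabla f(x)+o(R^{-\alpha})\quad\text{for }|x|\le R .
\]
So $\M-b$ satisfies \eqref{eq:asym} without the term $b\cdot\nabla f$. If also $a=0$, then $D(\M-b,R)=o(1)$. In that case either $D(\M-b,\cdot)\equiv0$, or a second application of proposition \ref{prop:asym} gives $\omega=\alpha$.

Two cases remain. If $\omega=\alpha$, then \eqref{eq:asym} says that $\sup_{\M\cap P_R}|f-c|\to0$. Thus $f\equiv c$ on $\M$, and lemma \ref{lem:leaf} applies. If $v=a\Phi$ with $a\ne0$, then a dilation by $\lambda$ multiplies $a$ by $\lambda^{-1-\alpha}$, so we can arrange that $a=\mp1$.
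\end{proof}

\section{Uniqueness of the nonstationary flows}\label{sec:unique}
In this section we show that flows of type $+$ are unique and mean convex at early times. The same results for type $-$ follow by exchanging $n$ and $m$.

\begin{definition}
A flow on $(-\infty,-1]$ is \emph{$(\eps,\eta)$-normal} if its time slices are nonempty and
\[
\big|f+\eps(|x|^2+2Nt)\big|\le\eta\eps|X|^2\quad\text{on the flow.}
\]
\end{definition}
If $\M$ is of type $+$, then the restriction of $\M/R$ to $t\le-1$ is $(R^{1+\alpha},o(1))$-normal as $R\to\infty$. Note that $R^{1+\alpha}\to0$.

\begin{lemma}\label{lem:normal}
Let $\M^j$ be $(\eps_j,\eta_j)$-normal, with $\eps_j,\eta_j\to0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $(x_j,t_j)\in\M^j$. The flows $(\M^j-(0,t_j))/|x_j|$, restricted to $t\le0$, subconverge to the stationary leaf $S_\sigma$, where $\sigma=\lim2N\eps_j|t_j||x_j|^{\alpha-1}\in[0,\infty)$. The convergence is smooth near regular points.
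\item For large $j$, the flow $\M^j$ is smooth, and $M^j_t$ is the normal graph of a function $h_j$ over $S_{2N\eps_j|t|}$. For each $k$, we have $\sup|x|^{k-1}|\nabla^kh_j|\to0$, uniformly in $t\le-1$.
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of lemma \ref{lem:normal}]
At points of $\M^j$ with $|x|\le1$ we have $f\ge\eps_j$. Hence $|x|\ge c\eps_j^{1/(1-\alpha)}$ everywhere on $\M^j$. Since $1+\alpha<0$, it follows that
\[
\eps_j|x|^{1+\alpha}\le C\eps_j^{2/(1-\alpha)}\to0 .
\]
Put $\sigma_j=2N\eps_j|t_j||x_j|^{\alpha-1}$. On compact sets, the rescaled flows in (i) satisfy
\[
f=\sigma_j(1+O(\eta_j))+O(\eps_j|x_j|^{1+\alpha}).
\]
They contain a point with $|x|=1$, so $\sigma_j$ is bounded. Now (i) follows from lemma \ref{lem:leaf}.

The leaves $S_{2N\eps_j|t_j|}/|x_j|=S_{\sigma_j}$ have the same limit. So, near each of its points $x$ and at scale $|x|$, the slice $M^j_t$ is a single small graph over $S_{2N\eps_j|t|}$. The nearest point projection to this leaf is therefore an injective, proper local diffeomorphism. It is onto because the leaf is connected. This proves (ii).
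\end{proof}

Fix $\gamma\in(-\frac{d-2}{2},\alpha)$. The next lemma prevents a weighted maximum from concentrating near the vertex.

\begin{lemma}\label{lem:inner}
Let $\sigma\ge0$. Let $v\ge0$ be an upper semicontinuous viscosity subsolution of $\partial_tv=\Delta v+|A|^2v$ on the regular part of $S_\sigma$, for $t\le0$. If $v\le|x|^\gamma$, then equality holds nowhere.
\end{lemma}
\begin{proof}[Proof of lemma \ref{lem:inner}]
If $\sigma=0$, this follows from $Lr^\gamma=(\gamma-\alpha)(\gamma+\alpha+d-2)r^{\gamma-2}<0$.

If $\sigma>0$, then $\phi=1/|\nabla f|$ is a positive Jacobi field on $S_\sigma$, comparable to $|x|^\alpha$. Given $\delta>0$, we have $v\le\delta\phi$ outside a compact set $K$. Let $\varphi>0$ be the first Dirichlet eigenfunction on a bounded smooth domain containing $K$ in its interior, with $(\Delta+|A|^2)\varphi=-\mu\varphi$. The existence of $\phi$ implies that $\mu>0$. By comparison,
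\[
v\le\delta\phi+Ce^{-\mu(t-t_1)}\varphi\quad\text{on }K\times[t_1,0],
\]
with $C$ independent of $t_1$. Letting $t_1\to-\infty$ and then $\delta\to0$, we get $v=0$.
\end{proof}

Let $\mathcal A=\Sigma\cap\{1\le r\le2\}$. By \eqref{eq:modes}, the space $\cP_{\alpha+2}$ has dimension $d+3$, it is invariant under time translation, and restriction to $\mathcal A\times\{-1\}$ is injective on it. Let $\Pi$ be the orthogonal projection of $L^2(\mathcal A)$ onto the space of these restrictions.

\begin{proposition}\label{prop:rigid}
Let $\M^j$ and $\hat\M^j$ be $(\eps_j,\eta_j)$-normal, with $\eps_j,\eta_j\to0$. Suppose that their graph functions $u_j,\hat u_j$ over $\mathcal A$ at time $-1$ satisfy $\Pi(u_j-\hat u_j)=0$. Then $\M^j=\hat\M^j$ for large $j$.
\end{proposition}
\begin{proof}[Proof of proposition \ref{prop:rigid}]
By lemma \ref{lem:normal}, $M^j_t$ is the normal graph of a function $v_j$ over $\hat M^j_t$, with small scale invariant norms. Along the normal segments joining the two slices, the derivative of $f$ is at least $c|x|^{-\alpha}$ in absolute value. On both flows $|f|\le C\eps_j|X|^2$. Hence $|v_j|\le C\eps_j|x|^\alpha|X|^2$.

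Fix $\beta\in(\alpha+2,1)$, which is not a degree, and put $W=|x|^\gamma|X|^{\beta-\gamma}$. Then $|v_j|/W\to0$ as $|X|\to\infty$. Suppose that $v_j\not\equiv0$ along a subsequence. Then $|v_j|/W$ attains a positive maximum $K_j$ at some $X_j=(x_j,t_j)$.

In each case below, the two rescaled flows converge smoothly to the same stationary hypersurface, away from its singular set. The difference of their graph functions solves a linear parabolic equation whose coefficients converge to those of $\partial_t-\Delta-|A|^2$. By interior estimates, the normalized functions $v_j$ subconverge locally smoothly to a solution $v$ of $\partial_tv=\Delta v+|A|^2v$.

\emph{Case 1: $|x_j|/|X_j|\to0$.} Rescale as in lemma \ref{lem:normal}(i), and normalize $v_j$ to have absolute value one at $X_j$. The limit satisfies $|v|\le|x|^\gamma$ on $S_\sigma\times(-\infty,0]$, with equality at some point. This contradicts lemma \ref{lem:inner}.

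\emph{Case 2: $|x_j|\ge c|X_j|$ and $|X_j|\to\infty$.} Rescale by $1/|X_j|$ about $(0,-1)$. Both flows converge to $\Sigma$. The functions $v_j/(K_j|X_j|^\beta)$ give a nonzero solution on $\Sigma^*\times(-\infty,0]$ with $|v|\le W$. This contradicts lemma \ref{lem:liouville}(iii).

\emph{Case 3: $|x_j|\ge c|X_j|$ and $|X_j|$ is bounded.} Without rescaling, $v_j/K_j$ subconverges to a nonzero solution on $\Sigma^*\times(-\infty,-1]$ with $|v|\le W$. By lemma \ref{lem:liouville}(i), $v\in\cP_\beta=\cP_{\alpha+2}$. On $\mathcal A\times\{-1\}$, the functions $(u_j-\hat u_j)/K_j$ also converge to $v$. So $\Pi v(\cdot,-1)=0$, and $v=0$. This is again a contradiction.
\end{proof}

\begin{proposition}\label{prop:unique}
Any two flows of type $+$ coincide at all sufficiently negative times, after a spacetime translation and a parabolic dilation of one of them.
\end{proposition}
\begin{proof}[Proof of proposition \ref{prop:unique}]
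Let $\M$ and $\hat\M$ be the flows. Take $R_j\to\infty$, and put $\eps_j=R_j^{1+\alpha}$. For small $\xi=(b,\tau,\ell)\in\R^{d+1}\times\R\times\R$, let $\M^{j,\xi}$ be the image of $\M/R_j$ under
\[
(x,t)\mapsto(e^\ell x+\eps_jb,\ e^{2\ell}t+\tau).
\]
Let $u_{j,\xi}$ and $\hat u_j$ be the graph functions of $\M^{j,\xi}$ and $\hat\M/R_j$ over $\mathcal A$ at time $-1$. The function $u_{j,\xi}$ depends continuously on $\xi$. By proposition \ref{prop:asym}, $u_{j,\xi}/\eps_j$ converges, uniformly in $\xi$, to the restriction of
\[
v_\xi=-e^{-(1+\alpha)\ell}\,r^\alpha\big(r^2+2N(t-\tau)\big)+b\cdot\nu ,
\]
and $\hat u_j/\eps_j$ converges to the restriction of $v_0$.

At $\xi=0$, the derivatives of $v_\xi$ in $b_i$, $\tau$ and $\ell$ are $\nu_i$, $2Nr^\alpha$ and $(1+\alpha)\Phi$. They form a basis of $\cP_{\alpha+2}$. So $\xi\mapsto\Pi(v_\xi-v_0)$ is a local diffeomorphism at $0$. By degree theory, there are $\xi_j\to0$ with $\Pi(u_{j,\xi_j}-\hat u_j)=0$.

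By \eqref{eq:f} and $-\alpha\le2$, the translation by $\eps_jb_j$ changes $f$ by $o(\eps_j)|X|^2$ on $\{t\le-1\}$. Hence the restrictions of $\M^{j,\xi_j}$ and $\hat\M/R_j$ to $t\le-1$ are both $(\eps_j,o(1))$-normal. Proposition \ref{prop:rigid} shows that they coincide for large $j$.
\end{proof}

\begin{lemma}\label{lem:convex}
A flow $\M$ of type $+$ is regular outside a compact subset of spacetime. It is strictly mean convex before its first singular time.
\end{lemma}
\begin{proof}[Proof of lemma \ref{lem:convex}]
The first statement follows from lemma \ref{lem:normal} at early times, and from proposition \ref{prop:asym} for large $|x|$. Orient $\M$ so that its normal is close to $\nabla f/|\nabla f|$ in these regions. We have $R^{-\alpha-2}u(Rx,R^2t)\to-\Phi$ smoothly, and $\partial_t\Phi>0$. So, for each $c>0$, we have $H>0$ wherever $|x|\ge c|X|$ and $|X|$ is large enough.

Suppose that $H$ takes negative values at arbitrarily negative times. Take $R_j\to\infty$, and restrict $\M/R_j$ to $t\le-1$. On this flow $|H|\le C/|x|$. With $W=|x|^\gamma|X|^{1-\gamma}$ and $H_-=\max(-H,0)$, we get $H_-/W\le C|X|^{-2}$, because $\gamma<-1$. So $H_-/W$ has a positive maximum at some $X_j=(x_j,t_j)$. By the previous paragraph, $|x_j|/|X_j|\to0$.

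Rescale as in lemma \ref{lem:normal}(i), and normalize $H_-$ to equal one at $X_j$. Since $\partial_tH=\Delta H+|A|^2H$, these functions are subsolutions. Their upper relaxed limit is a viscosity subsolution on $S_\sigma$ with $0\le v\le|x|^\gamma$, and equality holds at some point. This contradicts lemma \ref{lem:inner}.

Thus $H\ge0$ at early times. Since $H>0$ for large $|x|$, the weak and strong maximum principles give $H>0$ before the first singular time.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:class}]
We use theorem \ref{thm:exist}, whose proof in section \ref{sec:exist} does not rely on theorem \ref{thm:class}. For each $t_1<T$, corollary \ref{cor:tri} applies to the restriction of $\M$ to $t\le t_1$. By lemma \ref{lem:normal}, flows of type $\pm$ are not stationary at early times. So the same alternative holds for every $t_1$. The first alternative gives (i).

In the second alternative, by proposition \ref{prop:unique}, we can normalize $\M$ so that it agrees with $\M^+$ or $\M^-$ at early times. Let $t_*$ be the supremum of the times up to which they agree, and suppose that $t_*<\min(T,0)$. All points of $\M$ at time $t_*$ have density one, so they are regular. For $t\le t_1<T$, the flow $\M$ is a graph of bounded curvature outside a large ball, by proposition \ref{prop:asym}. Hence $\M$ is smooth with bounded curvature slightly beyond $t_*$. By (F5), the two flows agree beyond $t_*$, a contradiction. This gives (ii).

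The last assertion holds because $\Sigma$ is singular and $\M^\pm$ become singular at time $0$.
\end{proof}

\section{Construction of the nonstationary flows}\label{sec:exist}
In this section we prove theorem \ref{thm:exist}. We construct $\M^+$; the flow $\M^-$ is obtained by exchanging $n$ and $m$. Let $G=O(n)\times O(m)$.

Fix a smooth nonincreasing function $w_0$ which equals $1$ on $[0,2]$ and $-1$ on $[3,\infty)$. Let $w(r,t)$ be the bounded solution of $\cH w=0$ with initial value $w_0$, given by the Bessel heat kernel. It is continuous up to $r=0$. It is the only bounded solution on $\{r>0\}$, by comparison with small multiples of $r^{2-N}+r^2+2Nt$. We have
\[
w(0,t)=c_N\int_0^\infty w_0(\sqrt t\,s)\,s^{N-1}e^{-s^2/4}\,ds ,
\]
where $c_N$ normalizes the weight. Hence $\partial_tw(0,t)<0$ for $t>0$, and $w(0,t_1)<0$ for some $t_1>0$.

Let $\eps_j\to0$. Define $M_0^j$ to be $S_{\eps_j}$ in $B_{3/2}$, and to be the normal graph of
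\[
\frac{1+w_0}{2}\,\Psi_{\eps_j}+\frac{1-w_0}{2}\,\Psi_{-\eps_j}
\]
outside this ball. On $M_0^j$ we have $|f|\le\eps_j$. This hypersurface is the image of $S_{\eps_j}$ under a homeomorphism of $\R^{d+1}$ whose bi-Lipschitz constant tends to $1$. The area ratios of $S_{\eps_j}$ are at most $\Theta$, so the entropy of $M^j_0$ is at most $\Theta+o(1)<\Lambda$.

Let $\M^j$ be the maximal smooth evolution of $M_0^j$ given by (F5), defined on $[0,T_j)$. By uniqueness, it is parametrized by $G$-equivariant immersions of $\R^n\times\mathbf S^{m-1}$. Therefore
\begin{equation}\label{eq:axes}
M^j_t\cap\{x'=0\}\ne\emptyset,\qquad M^j_t\cap\{x''=0\}=\emptyset .
\end{equation}
Indeed, points fixed by $O(n)$ are mapped into $\{x'=0\}$. If a point were mapped into $\{x''=0\}$, its $O(m)$ orbit would be collapsed, which is impossible for an immersion.

\begin{lemma}\label{lem:approx}
We have $|f|\le\eps_j$ on $\M^j$. Along a subsequence, $T_j\to T\in(0,t_1]$, the flow $\M^j$ has a singular point $(x_j,T_j)$ with $x_j\to0$, and $u_j/\eps_j\to r^\alpha w$ locally smoothly on $\Sigma^*\times(0,T)$.
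\end{lemma}
\begin{proof}[Proof of lemma \ref{lem:approx}]
The initial mean curvature has compact support. On compact subintervals of $[0,T_j)$, the maximum principle applied to $(1+|x|^2)^{1-\alpha}H^2$ gives $|H|\le C(1+|x|)^{\alpha-1}$. By \eqref{eq:f}, $f$ therefore tends to $-\eps_j$ at spatial infinity, uniformly on such subintervals. Comparison with the leaves now gives $|f|\le\eps_j$.

By (F4) near the initial time, and by lemma \ref{lem:leaf} afterwards, the flows are graphs over an exhaustion of $\Sigma^*$ up to time $\min(T_j,t_1)$. On compact subsets of $\Sigma^*$, the functions $u_j/\eps_j$ are bounded in every $C^k$ norm, up to the initial time. Any limit has the form $r^\alpha\tilde w$, where $\tilde w$ is a bounded radial solution of $\cH\tilde w=0$ with initial value $w_0$. So $\tilde w=w$.

Suppose that $T_j>t_1$ for infinitely many $j$. Choose $p_j\in M^j_{t_1}\cap\{x'=0\}$. Then $0\le c|p_j|^{1-\alpha}=f(p_j)\le\eps_j$, so $p_j\to0$. Proposition \ref{prop:lin}(ii) gives $f(p_j)/\eps_j\to w(0,t_1)<0$, a contradiction. Thus $T_j\le t_1$ for large $j$. By (F4), the curvature stays bounded outside a fixed large ball. So there is a singular point $(x_j,T_j)$, and $x_j\to0$ by the previous paragraph.

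Finally, suppose that $T_j\to0$. Since $|\partial_tu_j|\le C\eps_j$ near $r=1$, we have $f/\eps_j\to1$ uniformly on the parabolic boundary of $\M^j\cap(B_1\times[0,T_j))$. By comparison with the leaves, the same holds in the interior. In particular $|x_j|^{1-\alpha}\ge c\eps_j$. Applying (F4) to the leaf $S_{\eps_j}$ at scale $|x_j|$, we get $T_j\ge c|x_j|^2$. The flows $(\M^j-(0,T_j))/|x_j|$ thus subconverge, on a nontrivial time interval, to a flow contained in a single leaf. By lemma \ref{lem:leaf}, $(x_j,T_j)$ is regular for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:exist}]
Translate time so that $\M^j$ ends at time $0$, and write $D_j(\rho)=D(\M^j,\rho)$ for $\rho\le\rho_0=\sqrt T/2$. Fix $\beta\in(\alpha+2,1)$, which is not a degree.

\emph{Step 1. Choice of scale.} Since $D_j(\rho)\le C\rho$, the function $\rho^{-\beta}D_j(\rho)$ is bounded on $(0,\rho_0]$. Choose $\rho_j$ at which it is at least half of its supremum. Since $\partial_tw(0,T)\ne0$, lemma \ref{lem:approx} gives
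\[
\liminf_{j\to\infty}D_j(\rho)/\eps_j\ge c\rho^{\alpha+2}\quad\text{for all small }\rho .
\]
As $\beta>\alpha+2$, it follows that $\rho_j^{-\beta}D_j(\rho_j)/\eps_j\to\infty$. On the other hand, $D_j(\rho)\le\eps_j\rho^\alpha$. Hence $\rho_j\to0$.

Put $\tilde\M^j=\M^j/\rho_j$ and $\delta_j=D(\tilde\M^j,1)\in(0,C]$. By the choice of $\rho_j$,
\begin{equation}\label{eq:record}
D(\tilde\M^j,\rho)\le2\delta_j\rho^\beta\quad\text{for }0<\rho\le\rho_0/\rho_j .
\end{equation}
If $\delta_j\to0$ along a subsequence, corollary \ref{cor:lin} gives a solution $v$ with $\|v\|_1=1$ and $\|v\|_\rho\le2\rho^\beta$ for all $\rho>0$. This contradicts lemma \ref{lem:liouville}(iii). So $\tilde\M^j$ subconverges to a $G$-invariant flow $\M^\infty$ on $(-\infty,0]$ with
\[
D(\M^\infty,1)>0,\qquad D(\M^\infty,R)\le CR^\beta .
\]
By lemma \ref{lem:leaf}, its tangent flow at infinity is $\Sigma$ with multiplicity one.

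\emph{Step 2. The limit is singular.} Suppose that $|x_j|/\rho_j\to\infty$ along a subsequence. Since $x_j\to0$ and $\beta<1$, \eqref{eq:record} gives $D(\M^j/|x_j|,K)\to0$ for every $K$. By lemma \ref{lem:leaf}, $(x_j,0)$ would be a regular point of $\M^j$ for large $j$. So $x_j/\rho_j$ is bounded, and by (F1), $\M^\infty$ has a singular point at time $0$.

\emph{Step 3. The limit is of type $+$.} Apply proposition \ref{prop:asym} to $\M^\infty$. The leading term is $G$-invariant, so $b=0$. If $\omega=\alpha$, then $\M^\infty$ is a smooth stationary leaf $S_c$ with $c\ne0$, contrary to step 2. Thus, after a dilation, $\M^\infty$ is of type $+$ or $-$.

If it were of type $-$, then by lemma \ref{lem:normal} its early slices would be small $G$-invariant graphs over leaves $S_s$ with $s<0$. These meet $\{x''=0\}$ transversally. By smooth convergence, so would some slices of $\tilde\M^j$, contradicting \eqref{eq:axes}. Hence $\M^\infty$ is of type $+$.

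\emph{Step 4. Conclusion.} By lemma \ref{lem:convex} and step 2, the singular set of $\M^\infty$ is compact and nonempty. Translate its first singular time to $0$, and let $\M^+$ be the restriction to $t<0$. This flow is smooth, properly embedded and $G$-invariant, and it satisfies \eqref{eq:type}. It is strictly mean convex by lemma \ref{lem:convex}. Lemma \ref{lem:normal}(ii), applied to $\M^+/R$ at time $-1$, shows that $M_t^+$ is a graph over $S_{2N|t|}$ whose scale invariant norms tend to zero as $t\to-\infty$. Therefore $|t|^{-1/(1-\alpha)}M_t^+\to S_{2N}$ locally smoothly.
\end{proof}

\end{document}
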